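\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ddbar}{\partial\overline{\partial}}
\newcommand{\norm}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}

\title{A gluing construction of K3 surfaces with stable closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct Ricci-flat K\"ahler metrics on projective K3 surfaces with simple closed geodesics along which the curvature tensor vanishes, so that these geodesics and all their iterates are stable. The metrics are obtained by gluing Eguchi--Hanson spaces, aligned with the diagonals of a cube, into a flat orbifold.
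\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In the paper \cite{BY}, Bourguignon and Yau showed that a closed geodesic of a Ricci-flat K\"ahler metric on a K3 surface can be stable only if the whole curvature tensor $\Rm$ vanishes along it (see also \cite{B}). Here geodesics are non-constant, and a closed geodesic is called {\it stable} if the second variation of its energy is non-negative. This imposes infinitely many conditions on a metric which depends on finitely many parameters, and it raises the question whether stable closed geodesics occur on any K3 surface.

The question gained new interest when Gao and Douglas \cite{GD} predicted, on physical grounds, locally minimizing closed geodesics on compact Calabi--Yau manifolds. Oliveira \cite{O} located closed geodesics on collapsing K3 surfaces and computed their indices. Lye \cite{L} found restrictions on stable closed geodesics near the orbifold limit, and also proposed examples on a highly symmetric Kummer surface. As we understand that proposal, the geodesics lie on a torus fixed by a holomorphic isometry of order four, and their stability rests on the flatness of this torus. We will see in Section~\ref{sec:calculation} that, near the orbifold limit, the torus is not flat and contains no stable closed geodesic. We know of no other proposed example.

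In this paper we answer the question affirmatively, using isometries which rotate the sphere of complex structures.

\begin{theorem}\label{thm:main}
There exist a projective K3 surface and an ample class on it whose Ricci-flat K\"ahler metric has a simple closed geodesic along which $\Rm$ and $\nabla\Rm$ vanish. In particular, this geodesic and all its iterates are stable. There is also a Ricci-flat Enriques surface with a non-contractible simple closed geodesic having the same properties.

Moreover, there is a five-parameter family, up to homothety, of Ricci-flat K3 surfaces with two disjoint stable simple closed geodesics. Every complex K3 surface has arbitrarily small deformations on which a member of this family is a K\"ahler metric.
\end{theorem}

Stability always refers to the second variation. We do not claim that these geodesics are local minima of the length, which is the stronger property considered in \cite{GD}.

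Our metrics come from the Kummer construction, which was suggested in \cite{GP} and carried out in \cite{T,LS,D2}. We start from one of the following two pairs of a lattice $L\subset\R^3$ and a group $G\subset SO(3)$:
\begin{enumerate}[label=(\alph*)]
\item $L=\Z^3$, and $G$ is the {\it octahedral group} of signed permutation matrices of determinant one;
\item $L=\{x\in\Z^3\mid x_1+x_2+x_3\in 2\Z\}$, and $G$ is the {\it tetrahedral group}, generated by the cyclic permutations and the even sign changes of the coordinates.
\end{enumerate}
For $\ell>0$, let $G$ act on the second factor of the flat torus
\[
T:=(\R_t/\ell\Z)\times(\R^3_x/L).
\]
In both cases $c:=(\frac12,\frac12,\frac12)$ is fixed by $G$ modulo $L$. Hence $G$ and the two involutions
\[
\iota(t,x):=(-t,\,c-x),\qquad s(t,x):=(t+\ell/2,\,x)
\]
commute with one another. Let $Z$ be the set of the sixteen fixed points of $\iota$. The $x$-coordinate of a point $p\in Z$ is congruent modulo $\Z^3$ to a unique vector $y_p\in\{\pm\frac14\}^3$. The unit vectors $u_p:=y_p/|y_p|$ satisfy
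\begin{equation}\label{eqn:directions}
u_{Ap}=Au_p\quad(A\in G),\qquad u_{s(p)}=u_p.
\end{equation}

For $v\in\R^3$ we put
\[
\omega^0_v:=\sum_{(i,j,k)}v_i\,(dt\wedge dx_i+dx_j\wedge dx_k),
\]
where the sum is over the cyclic permutations of $(1,2,3)$. If $|u|=1$, then $\omega_u^0$ is the K\"ahler form of the flat metric for a complex structure $I_u$. We define a closed $4$-manifold $X$ by blowing up each singular point $p\in Z$ of $T/\iota$ {\it with respect to its own complex structure $I_{u_p}$}, and we denote the exceptional spheres by $E_p$. An element $A\in G$ is holomorphic as a map from $(T,I_u)$ to $(T,I_{Au})$. Thus $G$ and $s$ act smoothly on $X$ by \eqref{eqn:directions}.

The circles $\{x=kc\}\subset T$ with $k\in\Z$ are fixed pointwise by $G$. Thanks to the shift by $c$ in the definition of $\iota$, they avoid $Z$. The order of $c$ modulo $L$ is two in case (a) and four in case (b), and $\iota$ sends the $k$-th circle to the $(1-k)$-th. We therefore obtain one embedded circle $\gamma_0\subset X$ in case (a), and two disjoint embedded circles $\gamma_0,\gamma_2\subset X$ in case (b).

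Now fix a compact interval $J\subset\R_{>0}$ and choose parameters
\begin{equation}\label{eqn:parameters}
\ell\in J,\qquad a_p\in[\ve^2,2\ve^2]\quad(p\in Z),\qquad a_{Ap}=a_p\quad(A\in G).
\end{equation}
Put $\Gamma:=G\times\langle s\rangle$ if $a_{s(p)}=a_p$ for all $p$, and $\Gamma:=G$ otherwise. We let $\Gamma$ act on $\R^3$ through $G$. A triple of $2$-forms on $X$, regarded as a linear map $v\mapsto\omega_v$ on $\R^3$, is called {\it equivariant} if $A^*\omega_{Av}=\omega_v$ for all $A\in\Gamma$.

\begin{theorem}\label{thm:main1}
There exists $\ve_0>0$ such that the following hold for all $0<\ve<\ve_0$ and all parameters \eqref{eqn:parameters}.
\begin{enumerate}[label=(\roman*)]
\item The manifold $X$ is a K3 surface with a $\Gamma$-invariant hyperk\"ahler metric $\widehat g$, whose triple of K\"ahler forms $\widehat\omega$ is equivariant.
\item There are classes $S_i,S_i'$ $(i=1,2,3)$ which, together with the $E_p$, form a basis of $H_2(X,\Q)$ and have the following property. The span $H^+\subset H^2(X,\R)$ of the classes $[\widehat\omega_v]$ consists of the classes $\kappa_v$ $(v\in\R^3)$ with periods
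\[
\kappa_v(S_i)=2\ell v_i,\qquad \kappa_v(S_i')=4v_i,\qquad \kappa_v(E_p)=\pi a_p\langle v,u_p\rangle.
\]
\item The circles $\gamma_k$ are geodesics of $\widehat g$ along which $\Rm=0$. In case (a), $\nabla\Rm$ also vanishes along $\gamma_0$.
\end{enumerate}
\end{theorem}

Section~\ref{sec:preliminaries} collects the facts on geodesics, triples and the Laplacian that we need. In Section~\ref{sec:forms} we build an approximate solution and solve the linearized problem equivariantly. The main theorems are proved in Section~\ref{sec:proofs}. Section~\ref{sec:calculation}, which is not used in these proofs, treats the torus mentioned above.

\section{Preliminaries}\label{sec:preliminaries}

\subsection{Stable closed geodesics}

The second variation of the energy at a closed geodesic $\gamma$ is given by the index form
\[
\mathcal I(V)=\int_\gamma\left(|\nabla_{\dot\gamma}V|^2-\langle R(V,\dot\gamma)\dot\gamma,V\rangle\right)
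\]
on periodic vector fields along $\gamma$. If $\Rm=0$ along $\gamma$, then $\gamma$ and all its iterates are clearly stable. We recall the part of the converse from \cite{BY} which is used in Section~\ref{sec:calculation}.

\begin{lemma}\label{lem:BY}
Along a stable closed geodesic $\gamma$ of a hyperk\"ahler $4$-manifold, every plane containing $\dot\gamma$ has sectional curvature zero.
\end{lemma}

\begin{proof}
Let $\gamma$ have unit speed, and let $I_1,I_2,I_3$ be the parallel complex structures. The fields $V_j=I_j\dot\gamma$ form a parallel, periodic, orthonormal frame of the normal bundle. Since $\Ric=0$, we have $\sum_j\mathcal I(V_j)=0$. As $\mathcal I\ge0$, each $V_j$ lies in the kernel of $\mathcal I$, that is, it is a Jacobi field. Since it is parallel, $R(V_j,\dot\gamma)\dot\gamma=0$.
\end{proof}

\begin{lemma}\label{lem:symmetry}
Let the tetrahedral or the octahedral group $G$ act isometrically on a Ricci-flat $4$-manifold. Assume that it fixes an embedded circle $\gamma$ pointwise, and acts on the tangent spaces along $\gamma$ as $\R\oplus\R^3$, where $\R$ is trivial and $\R^3$ is standard. Then $\gamma$ is a geodesic and $\Rm=0$ along $\gamma$. If $G$ is octahedral, then also $\nabla\Rm=0$ along $\gamma$.
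\end{lemma}

\begin{proof}
The geodesic curvature vector of $\gamma$ is an invariant normal vector, so it is zero. The curvature tensor is the sum of the two halves $W^\pm$ of the Weyl tensor, which are trace-free symmetric endomorphisms of $\Lambda^\pm$. At a point of $\gamma$, both $\Lambda^+$ and $\Lambda^-$ are isomorphic to the irreducible representation $\R^3$. The eigenspaces of $W^\pm$ are invariant. Hence $W^\pm$ is a scalar, and so it is zero.

Next, $\nabla W^\pm$ is an invariant element of $(\R\oplus\R^3)\otimes S^2_0\R^3$. We have just seen that $S^2_0\R^3$ has no invariant vector, so it suffices to show that it does not contain $\R^3$ when $G$ is octahedral. It is the sum of the $2$-dimensional space of diagonal matrices and the $3$-dimensional space of off-diagonal matrices. A rotation by $\pi/2$ has trace $-1$ on the latter, whereas its trace on $\R^3$ is $1$.
\end{proof}

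\subsection{Definite triples and the Eguchi--Hanson metric}\label{subsec:triples}

We use Donaldson's description of hyperk\"ahler metrics \cite{D1}; see also \cite[\S2]{F}. Let $\mu$ be a volume form on a $4$-manifold. A triple $(\omega_1,\omega_2,\omega_3)$ of $2$-forms is {\it definite} if the matrix $Q$ given by
\[
\omega_i\wedge\omega_j=2Q_{ij}\,\mu
\]
is everywhere positive definite. There is then a unique Riemannian metric with volume form $\mu$ whose bundle $\Lambda^+$ is spanned by the $\omega_i$. If the $\omega_i$ are closed and $Q$ is the identity matrix, then this metric is hyperk\"ahler, hence Ricci-flat. Its K\"ahler forms are $\omega_v=\sum v_i\omega_i$ with $|v|=1$.

Let $r$ be the distance from the origin in $\C^2$. For $a>0$ put
\[
F_a(r):=\sqrt{r^4+a^2}-a\operatorname{arsinh}(a/r^2).
\]
The form $\frac{\sqrt{-1}}2\ddbar F_a$ has the same square as the flat form $\frac{\sqrt{-1}}2\ddbar r^2$. It extends to a K\"ahler form on the blow-up of $\C^2/\pm1$, for which the exceptional curve has area $\pi a$. The standard holomorphic $2$-form extends to the blow-up without zeros. Together they define the Eguchi--Hanson metric \cite{EH}. It is $a$ times a fixed complete hyperk\"ahler metric of bounded geometry, and for $r^2\ge a$ we have
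\begin{equation}\label{eqn:EH}
F_a(r)-r^2=-\frac{a^2}{2r^2}+O(a^4r^{-6}),
\end{equation}
with the corresponding estimates for all derivatives.

\subsection{An estimate for the Poisson equation}

We write $\Delta=dd^*+d^*d$.

\begin{lemma}\label{lem:poisson}
Let $(M,g)$ be a closed connected $4$-manifold with $\Ric\ge-g$ and diameter at most $D$. There is a constant $C$, depending only on $D$, such that every $C^2$ function $f$ of mean zero satisfies
\[
\sup|f|+\sup|df|\le C\sup|\Delta f|.
\]
\end{lemma}

\begin{proof}
Put $h=\Delta f$ and $h_\tau=e^{-\tau\Delta}h$, so that $f=\int_0^\infty h_\tau\,d\tau$. The first positive eigenvalue of $\Delta$ is at least some $\lambda=\lambda(D)>0$ by \cite{LY1}. The heat kernel at time one is at most $C/\operatorname{Vol}(M)$ by \cite{LY2} and volume comparison. Together with the maximum principle, these facts give
\[
\sup|h_\tau|\le Ce^{-\lambda\tau}\sup|h|\qquad(\tau\ge0).
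\]
By the Bochner formula, $\tau|dh_\tau|^2+2h_\tau^2$ is a subsolution of the heat equation for $\tau\le1$. Hence $\sup|dh_\tau|\le(2/\tau)^{1/2}\sup|h|$ for $\tau\le1$, and likewise $\sup|dh_\tau|\le\sqrt2\sup|h_{\tau-1}|$ for $\tau\ge1$. Integrating these bounds in $\tau$ proves the lemma.
\end{proof}

\section{Closed $2$-forms on $X$}\label{sec:forms}

From now on $\ve$ is small, and all constants are independent of $\ve$ and of the parameters \eqref{eqn:parameters}.

Put $\rho=\min(1,\min J)/10$. The balls of radius $2\rho$ about the points of $Z$ are embedded in $T$, mutually disjoint, and disjoint from the circles $\{x=kc\}$. Let $r_p$ be the distance from $p$. Fix a smooth function $\chi$ with $\chi=1$ on $[0,\rho]$ and with support in $[0,2\rho)$. We define closed forms
\begin{equation}\label{eqn:approx}
\omega_v:=\omega_v^0+\sum_{p\in Z}\langle v,u_p\rangle\,
\frac{\sqrt{-1}}2\,\partial_p\overline\partial_p\Bigl(\chi(r_p)\bigl(F_{a_p}(r_p)-r_p^2\bigr)\Bigr),
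\end{equation}
where $\partial_p$ and $\overline\partial_p$ are taken with respect to $I_{u_p}$.

On $\{r_p\le\rho\}$, the form $\omega_{u_p}$ is the Eguchi--Hanson K\"ahler form. For $v\perp u_p$, the form $\omega_v=\omega^0_v$ is there the real part of a constant $I_{u_p}$-holomorphic $2$-form. Thus the $\omega_v$ extend smoothly to $X$, and the flat volume form extends to a $\Gamma$-invariant volume form $\mu$ on $X$. The triple $\omega$ is equivariant by \eqref{eqn:directions}. We write $\omega_i$ for its values on the standard basis.

The triple is hyperk\"ahler outside the annuli $\{\rho\le r_p\le2\rho\}$. On these annuli, \eqref{eqn:EH} shows that $\omega-\omega^0=O(\ve^4)$ with all derivatives. Hence the triple is definite, and its metric $g$ is $\Gamma$-invariant. This metric has $\Ric\ge-g$ and uniformly bounded diameter. Moreover, $\ve^{-2}g$ has uniformly bounded geometry: its curvature is bounded with all derivatives, and its injectivity radius is greater than a constant $c_0>0$.

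For a tensor $\xi$ on $X$ we put
\[
\norm{\xi}:=\sup|\xi|_g+\ve^{1/2}\sup_{0<d(y,y')\le c_0\ve}\frac{|\xi(y)-\xi(y')|_g}{d(y,y')^{1/2}},
\]
where the values are compared by parallel transport. This is a $\Gamma$-invariant norm on the H\"older space $C^{0,1/2}$, and it is submultiplicative up to a constant. The above description of $\omega$ gives
\begin{equation}\label{eqn:error}
\norm{Q-\mathrm{Id}}+\norm{\nabla\omega_i}+\norm{\nabla^2\omega_i}\le C\ve^4.
\end{equation}

\begin{lemma}\label{lem:schauder}
Every $f\in C^{2,1/2}(X)$ of mean zero satisfies
\[
\sup|f|+\norm{df}+\ve\norm{\nabla^2f}\le C\norm{\Delta f}.
\]
\end{lemma}

\begin{proof}
For each $y\in X$, apply the interior Schauder estimate for the metric $\ve^{-2}g$ to $f-f(y)$, on a ball of fixed radius about $y$. On this ball $|f-f(y)|\le C\ve\sup|df|_g$. In terms of $g$, we obtain
\[
\ve\norm{df}+\ve^2\norm{\nabla^2f}\le C\bigl(\ve^2\norm{\Delta f}+\ve\sup|df|\bigr).
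\]
Now use Lemma~\ref{lem:poisson}.
\end{proof}

\begin{proposition}\label{prop:inverse}
There is a linear map $P$ from self-dual $2$-forms of class $C^{0,1/2}$ to closed $2$-forms of the same class, which commutes with $\Gamma$ and satisfies
\[
(P\beta)^+=\beta,\qquad \norm{P\beta}\le C\ve^{-1}\norm{\beta}.
\]
Moreover, $P\beta$ has the form
\begin{equation}\label{eqn:form}
\sum_{j=1}^3\bigl(m_j\omega_j+2\,dd^*(f_j\omega_j)\bigr),\qquad m_j\in\R,\quad f_j\in C^{2,1/2}(X).
\end{equation}
\end{proposition}

\begin{proof}
Write $\beta=\sum_jh_j\omega_j$. Let $m_j$ be the mean of $h_j$, and let $f_j$ be the solution of mean zero of $\Delta f_j=h_j-m_j$. Define $P_0\beta$ by \eqref{eqn:form}. This definition is unchanged under a constant linear change of the frame $(\omega_j)$, so $P_0$ commutes with $\Gamma$. By Lemma~\ref{lem:schauder} and \eqref{eqn:error}, we have $\norm{P_0\beta}\le C\ve^{-1}\norm\beta$.

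Every self-dual form $\alpha$ satisfies $2(dd^*\alpha)^+=\Delta\alpha$. The forms $\omega_j$ are closed and self-dual, hence harmonic. The Weitzenb\"ock formula therefore gives
\[
\Delta(f_j\omega_j)=(\Delta f_j)\,\omega_j-2\nabla_{\nabla f_j}\omega_j.
\]
It follows that
\[
(P_0\beta)^+=\beta+\mathcal E\beta,\qquad \mathcal E\beta:=-2\sum_j\nabla_{\nabla f_j}\omega_j.
\]
The operator $\mathcal E$ acts on self-dual forms and commutes with $\Gamma$. Its norm is at most $C\ve^4$, again by Lemma~\ref{lem:schauder} and \eqref{eqn:error}. Thus $P:=P_0(1+\mathcal E)^{-1}$ has all the required properties.
\end{proof}

\section{Proofs of main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:main1} $(i)$}

Let $\mathcal B$ be the Banach space of $C^{0,1/2}$ functions $B$ on $X$, with values in the symmetric $3\times3$ matrices, such that
\[
\langle B(Ay)Av,Aw\rangle=\langle B(y)v,w\rangle\qquad(A\in\Gamma,\ y\in X,\ v,w\in\R^3).
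\]
Note that $Q\in\mathcal B$. For $B\in\mathcal B$ we put
\[
\eta_i(B):=P\Bigl(\sum_j(BQ^{-1})_{ij}\,\omega_j\Bigr).
\]
By Proposition~\ref{prop:inverse}, $\eta=\eta(B)$ is an equivariant triple of closed forms with
\[
\eta_i\wedge\omega_j=2B_{ij}\,\mu,\qquad \norm{\eta_i}\le C\ve^{-1}\norm B.
\]
Hence
\[
(\omega_i+\eta_i)\wedge(\omega_j+\eta_j)=2(Q+2B)_{ij}\,\mu+\eta_i\wedge\eta_j.
\]
The right-hand side equals $2\delta_{ij}\mu$ exactly when $B$ is a fixed point of the map $\Psi\colon\mathcal B\to\mathcal B$ given by
\[
\Psi(B)_{ij}:=\frac12(\delta_{ij}-Q_{ij})-\frac{\eta_i(B)\wedge\eta_j(B)}{4\mu}.
\]
We have $\norm{\Psi(0)}\le C_0\ve^4$ by \eqref{eqn:error}, and
\[
\norm{\Psi(B)-\Psi(B')}\le C\ve^{-2}\bigl(\norm B+\norm{B'}\bigr)\norm{B-B'}.
\]
On the closed ball of radius $2C_0\ve^4$, the Lipschitz constant of $\Psi$ is thus $O(\ve^2)$. For small $\ve$, the map $\Psi$ is a contraction of this ball. Its fixed point gives a triple $\eta$ with $\norm{\eta_i}\le C\ve^3$.

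To see that $\eta$ is smooth, write each $\eta_i$ in the form \eqref{eqn:form}, with constants $m_{ij}$ and functions $f_{ij}\in C^{2,1/2}$. The nine equations
\[
\eta_i\wedge\omega_j+\tfrac12\,\eta_i\wedge\eta_j=(\delta_{ij}-Q_{ij})\,\mu
\]
form a nonlinear second order system with smooth coefficients for the nine functions $f_{ij}$. The principal part of its linearization is $(\dot f_{ij})\mapsto(2\sum_kQ_{kj}\Delta\dot f_{ik})$, up to a term with coefficients of size $O(\ve^3)$. The system is therefore elliptic, and its $C^{2,1/2}$ solutions are smooth \cite[\S6.8]{M}.

By \S\ref{subsec:triples}, the equivariant triple $\widehat\omega:=\omega+\eta$ defines a hyperk\"ahler metric $\widehat g$. The group $\Gamma$ preserves $\mu$ and the span of this triple, so it preserves $\widehat g$. Finally, a compact hyperk\"ahler $4$-manifold is a torus or a K3 surface, and the Euler characteristic of $X$ is $(0-16)/2+16\cdot2=24$. \qed

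\subsection{Proof of Theorem \ref{thm:main1} $(ii)$}

By \eqref{eqn:form}, each $[\widehat\omega_i]$ is a linear combination of the $[\omega_j]$. The three classes $[\widehat\omega_i]$ are independent, since their intersection matrix is positive definite. Hence $H^+$ consists of the classes $\kappa_v:=[\omega_v]$.

Note that $2\Z^3\subset L$. For a cyclic permutation $(i,j,k)$ of $(1,2,3)$, let $S_i$ be the class of the $(t,x_i)$-plane modulo $\ell\Z\times2\Z$, and let $S_i'$ be the class of the $(x_j,x_k)$-plane modulo $(2\Z)^2$. These tori are at distance at least $1/4>2\rho$ from $Z$. They therefore map to $X$, and $\omega_v=\omega^0_v$ on them. This gives the periods $2\ell v_i$ and $4v_i$. The period on $E_p$ is $\pi a_p\langle v,u_p\rangle$ by \S\ref{subsec:triples}.

The six tori form a basis of $H_2(T/\iota,\Q)=H_2(T,\Q)$. Since the links of the singular points are rational homology spheres, the Mayer--Vietoris sequence shows that the $E_p$ complete them to a basis of $H_2(X,\Q)$. \qed

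\subsection{Proof of Theorem \ref{thm:main1} $(iii)$}

A neighborhood of $\gamma_k$ in $X$ is $G$-equivariantly diffeomorphic to a neighborhood of $\{x=kc\}$ in $T$. The latter is the product of a circle and a ball in $\R^3$, and $G$ acts linearly on the ball. Since $\widehat g$ is Ricci-flat and $G$-invariant, Lemma~\ref{lem:symmetry} applies. \qed

\subsection{Proof of Theorem \ref{thm:main}}

First consider case (a), with $\ell=1$ and with all $a_p$ equal to a number $a$ such that $\pi a\in\Q$. By Theorem~\ref{thm:main1}~$(ii)$, the space $H^+$ contains a nonzero integral class. After $\widehat g$ is multiplied by a constant, this class is the K\"ahler class of one of its complex structures. By Kodaira's theorem, the resulting K3 surface is projective and the class is ample. The geodesic $\gamma_0$ has the required properties by Theorem~\ref{thm:main1}~$(iii)$.

For the same parameters we have $s\in\Gamma$. Put $\sigma:=s\circ\operatorname{diag}(1,-1,-1)$. On $T$, the map $\sigma$ translates $t$ by $\ell/2$, and $\sigma\iota$ translates $x_2$ by $1/2$. Neither has a fixed point, so $\sigma$ acts freely on $T/\iota$, and hence on $X$. It is an isometric involution which preserves $\widehat\omega_1$, so it is holomorphic for the corresponding complex structure. The quotient $X/\sigma$ is thus a Ricci-flat K\"ahler Enriques surface. As $\sigma$ rotates $\gamma_0$ by half a turn, $\gamma_0/\sigma$ is a simple closed geodesic which does not lift to a closed loop in $X$. It is therefore non-contractible, and $\Rm$ and $\nabla\Rm$ vanish along it.

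Next consider case (b), where $\gamma_0$ and $\gamma_2$ are disjoint stable simple closed geodesics. By \eqref{eqn:directions}, the stabilizer of $p\in Z$ in $G$ fixes $u_p$, so it has order one or three. Since $G$ has order twelve and preserves the coordinate $t$, each orbit in $Z$ has at most eight points, and hence exactly four. Thus \eqref{eqn:parameters} leaves five free parameters, namely $\ell$ and four values of $a_p$. By Theorem~\ref{thm:main1}~$(ii)$, they are determined by the position of $H^+$ relative to the basis $S_i,S_i',E_p$. A homothety between two members of the family matches their spaces $H^+$, and it acts on this basis by a rational matrix. Each homothety class therefore occurs for at most countably many values of the five parameters.

Finally, take $\ell$ irrational. Comparing the periods on $S_i$ and $S_i'$, we see that $H^+$ contains no nonzero rational class. Choose any complex structure $I$ of the hyperk\"ahler metric. Its period, regarded as an oriented positive $2$-plane in $H^2(X,\R)$, is contained in $H^+$. A theorem of Verbitsky \cite{V} states that an oriented positive $2$-plane containing no nonzero rational vector has a dense orbit in the period domain under the orthogonal group of the K3 lattice. By the local and global Torelli theorems \cite[Chapters~6 and~7]{H}, every complex K3 surface then has arbitrarily small deformations biholomorphic to $(X,I)$. \qed

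\section{Calculation of the curvature on the square Kummer surface}\label{sec:calculation}

A holomorphic isometry which fixes a complex curve pointwise places no local restriction on the curvature of that curve. Indeed, every real analytic K\"ahler metric occurs on the fixed locus of an isometric circle action on a possibly incomplete hyperk\"ahler manifold \cite{Fe}. In this section we compute this curvature, to leading order, for the torus mentioned in the introduction.

Let $Y$ be the Kummer surface of $T'=\C^2_{(z,w)}/\Z[\sqrt{-1}]^2$, and put $\Lambda=(\frac12\Z[\sqrt{-1}])^2$. With $\chi$ as in Section~\ref{sec:forms} for $\rho=1/10$, and with the flat K\"ahler form $\omega^0$, consider the K\"ahler form
\[
\omega=\omega^0+\frac{\sqrt{-1}}2\ddbar\psi,\qquad
\psi:=\sum_p\chi(r_p)\bigl(F_{\ve^2}(r_p)-r_p^2\bigr),
\]
where $p$ runs over the sixteen $2$-torsion points. Let $g_\ve$ be the Ricci-flat K\"ahler metric in the class $[\omega]$. The automorphism $(z,w)\mapsto(z,\sqrt{-1}\,w+\frac12)$ has order four and preserves this class, so it is an isometry of $g_\ve$. It fixes pointwise the torus
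\[
M:=\{w=w_0\}\subset Y,\qquad w_0:=(1+\sqrt{-1})/4,
\]
which is therefore totally geodesic.

\begin{proposition}
For all sufficiently small $\ve$, the Gauss curvature $K_\ve$ of $(M,g_\ve)$ does not vanish identically along any geodesic of $M$. In particular, $M$ is not flat and contains no stable closed geodesic of $(Y,g_\ve)$.
\end{proposition}

\begin{proof}
The K\"ahler form of $g_\ve$ is $\omega+\frac{\sqrt{-1}}2\ddbar\varphi$, where $\varphi$ has mean zero. Its square is $\nu(\omega^0)^2$ for a constant $\nu=1+O(\ve^4)$. In terms of the Laplacian of $\omega$, this equation reads
\[
\frac14\Delta\varphi=\frac{\omega^2-\nu(\omega^0)^2+\bigl(\frac{\sqrt{-1}}2\ddbar\varphi\bigr)^2}{\omega^2}.
\]
The right-hand side has mean zero for every $\varphi$, and its norm is $O(\ve^4)$ for $\varphi=0$. Lemma~\ref{lem:schauder} holds for the metric of $\omega$, with the same proof. Hence the contraction argument of Section~\ref{sec:proofs}, applied to the unknown $\Delta\varphi$, gives a solution with
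\[
\sup|\varphi|\le C\ve^4,\qquad\norm{\nabla^2\varphi}\le C\ve^3.
\]
By Calabi's uniqueness theorem it is the potential of $g_\ve$.

On $\C^2\setminus\Lambda$, the periodic function $\Phi:=\psi+\varphi$ satisfies
\[
\Phi_{z\bar z}+\Phi_{w\bar w}+\Phi_{z\bar z}\Phi_{w\bar w}-|\Phi_{z\bar w}|^2=\nu-1.
\]
On compact subsets, $\Phi=O(\ve^4)$, and $\nabla^2\Phi\to0$ in the usual $C^{0,1/2}$ norm. We may thus regard this as a linear elliptic equation for $\Phi$ with uniformly H\"older coefficients. The Schauder estimates and bootstrapping show that $\ve^{-4}\Phi$ is locally bounded in every $C^k$.

Suppose that the proposition fails along a sequence $\ve\to0$. After passing to a subsequence, $\ve^{-4}\Phi$ converges smoothly on compact subsets of $\C^2\setminus\Lambda$ to a periodic function $\Phi_0$ with constant Laplacian. By \eqref{eqn:EH} and the bound on $\varphi$, the function $\Phi_0+1/(2r_p^2)$ is bounded near each $p\in\Lambda$, and so it extends smoothly across $p$.

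Put $D=(\partial_z\partial_{\bar z})^2$. The series $\sum_{p\in\Lambda}D(r_p^{-2})$ converges absolutely, since its terms are $O(|p|^{-6})$. The sum $D\Phi_0+\frac12\sum_pD(r_p^{-2})$ extends to a periodic harmonic function on $\C^2$, so it is a constant $C_1$. For $p=(z_p,w_p)$, write
\[
b_p=|w_0-w_p|>0,\qquad q_p=|z-z_p|^2+b_p^2.
\]
Using $\partial_z\partial_{\bar z}\,q_p^{-n}=n^2q_p^{-n-1}-n(n+1)b_p^2q_p^{-n-2}$ twice, we obtain
\begin{equation}\label{eqn:k}
k(z):=D\Phi_0(z,w_0)=C_1-2\sum_{p\in\Lambda}\left(\frac1{q_p^3}-\frac{6b_p^2}{q_p^4}+\frac{6b_p^4}{q_p^5}\right).
\end{equation}

The metric induced on $M$ is $(1+\Phi_{z\bar z})|dz|^2$. It converges smoothly to the flat metric, and $\ve^{-4}K_\ve\to-2k$ uniformly. By assumption, there are geodesic segments of length one on which $K_\ve=0$. A subsequence of them converges to a straight segment $z=z_0+\tau e$, with $|e|=1$ and $0\le\tau\le1$, on which $k=0$.

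Along this line we have $q_p=(\tau-\tau_p)^2+d_p^2$, with $\tau_p\in\R$ and $d_p\ge b_p>0$. The series \eqref{eqn:k} therefore continues to a meromorphic function of $\tau\in\C$, which must vanish identically. Fix $p\in\Lambda$. The terms which are singular at $\tau=\tau_p+\sqrt{-1}\,d_p$ are the finitely many with $(\tau_{p'},d_{p'})=(\tau_p,d_p)$. They all have $q_{p'}=q_p$, and the total coefficient of $q_p^{-5}$ is $-12\sum_{p'}b_{p'}^4\neq0$. So the function has a pole of order five, which is a contradiction.

Since $M$ is totally geodesic, $K_\ve$ is the sectional curvature of $g_\ve$ on the tangent planes of $M$. The last assertion now follows from Lemma~\ref{lem:BY}.
\end{proof}

\end{document}
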